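\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
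\numberwithin{equation}{subsection}

\title[Orthogonal polynomials with mixed hard and soft edges]
{Planar orthogonal polynomials\\ with mixed hard and soft edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42C05, 35R35, 41A60, 60B20}
\keywords{Planar orthogonal polynomial, hard wall, Schwarz function,
Szeg\H{o}--Widom asymptotics, polynomial Bergman kernel}

\begin{document}

\begin{abstract}
We find the strong asymptotics of the orthogonal polynomial of degree $n$ for
the planar weight $\e^{-2nQ}$ cut off at a hard wall. The potential and the
wall are real-analytic. The wall may have any position relative to the droplet,
and no regularity of the droplet boundary is assumed. We first prove a theorem
of Sakai type: if the droplet has finitely many components, then its boundary
consists of finitely many analytic arcs, and passes from a free arc to the wall
only tangentially. We then show that, in the absence of outposts, the
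polynomials and their reproducing kernel are governed by a Szeg\H{o}--Widom
problem whose weight has order $n^{-1/2}$ on soft arcs and $n^{-1}$ on hard arcs.
For a connected droplet, the squared norm of the monic polynomial contains the
factor $n^{-(1+\theta)/2}$, where $\theta$ is the harmonic measure of the hard
arcs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Orthogonal polynomials confined by a wall}
Let $\scrD\subset\C$ be a nonempty open set whose boundary, the \emph{wall}, is
a smooth real-analytic curve with $\scrD$ on one side. The wall may be unbounded,
disconnected or empty. Let the potential $Q$ and the weight $\omega>0$ be
real-analytic in a neighborhood of $\overline\scrD$. If $\scrD$ is unbounded, we
require that $\liminf Q(z)/\log|z|>1$ and $\omega=\Ordo(\e^{CQ})$ as $z\to\infty$
in $\overline\scrD$. For large $n$, we give the space $\Pol_n$ of polynomials of
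degree at most $n$ the inner product
\[
\langle f,g\rangle=\int_\scrD f\,\bar g\;\e^{-2nQ}\omega\,\dA ,
\]
where $\dA$ is Lebesgue measure. We write $P_n=\kappa_n\pi_n$ for the
orthonormal polynomial of degree $n$, with $\pi_n$ monic and $\kappa_n>0$. The
underlying Coulomb gas is the random normal matrix model conditioned to have all
its eigenvalues in $\scrD$.

Hedenmalm and Wennman described $P_n$ in two extreme situations. In
\cite{HW-ONP} there is no wall and the edge is soft. In \cite{HW-RH} the
potential is constant and the edge is hard. They raised the general problem in
\cite[Subsection~2.2]{HW-RH}, and pointed out that it requires an understanding
of a free boundary in the presence of a fixed wall. Cronvall and Wennman
\cite{CW} single out the case where the wall meets the free boundary as the
main source of difficulty for the orthogonal polynomials. We settle both the free
boundary question and, to leading order, the asymptotic question, under the two
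hypotheses stated next.

\subsection{The structure of the droplet}
The equilibrium measure $\mu$ minimizes the energy
\[
\iint\log\frac{1}{|z-w|}\,\diff\mu(z)\diff\mu(w)+2\int Q\,\diff\mu
\]
among probability measures on $\overline\scrD$. Its support $\calS$ is the
\emph{droplet}. For a suitable constant $\ell$, the function
\[
\check Q(z)=\int\log|z-w|\,\diff\mu(w)+\ell
\]
satisfies $\check Q\le Q$ on $\overline\scrD$, with equality on $\calS$. We put
$u=Q-\check Q$, and let $\Omega$ be the component of $\hat\C\setminus\calS$ which
contains $\infty$. Our hypotheses are:
\begin{itemize}
\item[(H1)] $\Delta Q>0$ on $\calS$, and $\calS$ has finitely many components.
\item[(H2)] $u>0$ on $\Omega\cap\overline\scrD$.
\end{itemize}
The second one excludes outposts, which are known to change the asymptotics
\cite{AJ}. By a \emph{circle domain} we mean a domain in $\hat\C$ bounded by
finitely many disjoint circles.

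\begin{thm}[Structure of the boundary]\label{thm:structure}
Assume {\rm(H1)}.

\noindent{\rm(a)} There is a finite set $Z\subset\partial\calS$ such that
$\partial\calS\setminus Z$ is a finite union of real-analytic arcs and closed
curves. Each is of one of three kinds: a \emph{free arc}, which lies in $\scrD$
and has the interior of $\calS$ on one side; an arc of the wall with the interior
of $\calS$ on one side; or a \emph{whisker}, that is, an arc of the wall which
has the complement of $\calS$ on both sides and carries a positive line density
of $\mu$.

\noindent{\rm(b)} The set $\hat\C\setminus\calS$ has finitely many components.
Each is the image of a circle domain under a conformal map which is continuous
up to the boundary. The map continues holomorphically across the boundary, except
at finitely many \emph{junctions}, where the image passes from a free arc to the
wall.

\noindent{\rm(c)} At a junction, the free arc is tangent to the wall. In a
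conformal coordinate $x+\imag y$ centered there, in which $\scrD=\{y>0\}$, it
satisfies
\[
y\sim\frac{\pi|x|}{\log(1/|x|)},\qquad y\sim c|x|^{k},\qquad\text{or}\qquad
y\sim c|x|^{k/2},
\]
with $c>0$ and $k\ge3$ odd. In the first case, the adjoining arc of the wall is
a whisker.
\end{thm}

The first case of (c) is the nondegenerate one. Thus the droplet will normally
have one-dimensional parts when its free boundary ends on the wall.

\subsection{Strong asymptotics}\label{ss:main}
Let $\psi:\calO\to\Omega$ be the conformal map from a circle domain, with
$\psi(\infty)=\infty$ and $\psi'(\infty)>0$. We take $Z$ from
Proposition~\ref{prop:regular} below and put $\calE=\psi^{-1}(Z)$, a finite
subset of $\partial\calO$. If $\Omega$ borders both sides of a whisker, these
sides correspond to different arcs of $\partial\calO$.

Let $\beta$ be the boundary value of $|\nabla u|\circ\psi$ from within $\calO$.
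A component of $\partial\calO\setminus\calE$ is \emph{soft} if its image is a
free arc. If the image lies in the wall, then either $\beta>0$ throughout and we
call the component \emph{hard}, or $\beta\equiv0$ and we call it \emph{critical}.
The \emph{effective weight} on $\partial\calO\setminus\calE$ is
\begin{equation}\label{eq:wn}
w_n=\omega\cdot
\begin{cases}
\sqrt{\pi/(n\Delta Q)}&\text{on soft arcs},\\
\tfrac12\sqrt{\pi/(n\Delta Q)}&\text{on critical arcs},\\
1/(2n\beta)&\text{on hard arcs},
\end{cases}
\end{equation}
where $\omega$ and $\Delta Q$ are evaluated at $\psi(\zeta)$. Let
$\diff\varpi=\varpi'|\diff\zeta|$ be the harmonic measure of $\calO$ at infinity.
Let $H_n$ be the Poisson extension to $\calO$ of
\[
\tfrac12\log\frac{\varpi'}{w_n|\psi'|},
\]
a function with at most logarithmic singularities. We define $\Phi_n$ to be the
multivalued holomorphic function on $\calO\setminus\{\infty\}$ with
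\[
|\Phi_n|=\exp\big(n\,\check Q\circ\psi+H_n\big),
\]
normalized so that a distinguished branch has $\Phi_n/\psi^n>0$ at infinity.

Let $\calH_n$ be the Hardy space of multivalued holomorphic functions $f$ on
$\calO$ such that $\Phi_nf$ is single-valued, with the norm of $L^2(\varpi)$.
Its reproducing kernel is denoted by $\kk_n(\zeta,\zeta')$, and we put
\[
B_n=\kk_n(\cdot,\infty)\big/\sqrt{\kk_n(\infty,\infty)}.
\]
These objects depend on $n$ only through the unimodular multipliers of $\Phi_n$.
If $\Omega$ is simply connected, then $B_n\equiv1$.

\begin{thm}[Exterior asymptotics]\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}. There is a constant $c>0$ such that, as
$n\to\infty$,
\[
P_n\circ\psi=\Phi_n\big(B_n+\Ordo(n^{-c})\big)
\]
uniformly on compact subsets of $\calO$, the point at infinity included. In
particular,
\[
\kappa_n=\e^{n\ell+H_n(\infty)}\sqrt{\kk_n(\infty,\infty)}\,
\big(1+\Ordo(n^{-c})\big).
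\]
\end{thm}

The functions $\psi$, $\Phi_n$ and $B_n$ continue across
$\partial\calO\setminus\calE$. Let $\chi$ be the cut-off function of
Subsection~\ref{ss:layer}. It equals one on $\calO$ and on a collar of width
$n^{-2/5}$ beyond $\partial\calO$, except in shrinking disks about the points of
$\calE$.

\begin{thm}[Asymptotics in norm]\label{thm:L2}
Under the same hypotheses,
\[
\|P_n-F_n\|=\Ordo(n^{-c}),\qquad\text{where}\quad
F_n(z)=\sum_{\psi(\zeta)=z}\chi(\zeta)\Phi_n(\zeta)B_n(\zeta).
\]
\end{thm}

The sum has at most two terms. Both are present along a whisker with $\Omega$ on
either side, where they interfere as for polynomials orthogonal on an interval.

\begin{cor}\label{cor:connected}
Assume in addition that $\Omega$ is simply connected. Let $\theta(\zeta)$ be the
harmonic measure of the hard arcs at $\zeta\in\calO$, and put
$\theta=\theta(\infty)$. Then
\[
\|\pi_n\|^2=n^{-\frac{1+\theta}{2}}\,\e^{-2n\ell}
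\exp\Big(\int\log\big(2\pi w_1|\psi'|\big)\diff\varpi\Big)
\big(1+\Ordo(n^{-c})\big),
\]
and, locally uniformly for $z=\psi(\zeta)\in\Omega$,
\[
|\pi_n(z)|=n^{\frac{\theta(\zeta)-\theta}{4}}\,
\e^{n(\check Q(z)-\ell)+H_1(\zeta)-H_1(\infty)}\big(1+\Ordo(n^{-c})\big).
\]
\end{cor}

So the power of $n$ is $-\frac12$ for a soft edge and $-1$ for a hard edge, and
in between it is determined by the geometry.

\begin{rem}
{\rm(a)} The weight $1_\scrD\e^{-2mQ}$ with degree $n=\tau m+\Ordo(1)$ is covered
for every $\tau>0$ such that $Q/\tau$ satisfies (H1) and (H2). One takes
$\omega=\e^{2(n/\tau-m)Q}$, and the estimates below are uniform over such weights.

\noindent{\rm(b)} We obtain the leading term only, and do not optimize $c$. On
$\partial\calS$ itself our asymptotics hold in the sense of Theorem~\ref{thm:L2};
no pointwise statement is made there.
\end{rem}

\subsection{Historical remarks}
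For fixed weights on a Jordan domain, the leading term goes back to Carleman
\cite{Carleman} and Suetin \cite{Suetin}, and the full expansion is in
\cite{HW-RH}. The Hardy spaces $\calH_n$ are those of Widom's theory \cite{Widom}
for measures on systems of curves and arcs.

For varying weights, the general results concern droplets whose outer boundary
is a single soft analytic Jordan curve. A full expansion was found in
\cite{HW-ONP} and sharpened by Hedenmalm \cite{Hed,Hed2}. Ameur and Cronvall
\cite{AC} obtained the exterior asymptotics of the reproducing kernel. Hard walls
were studied under rotational symmetry in \cite{Seo,ACC}. For a wall in the
interior of the droplet, local scaling limits were obtained in \cite{CW} by a
method which avoids orthogonal polynomials. We know of no earlier strong
asymptotics for an outer boundary with both hard and soft arcs, even for the
Gaussian weight on a half-plane.

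Without a wall, Theorem~\ref{thm:structure} follows from Sakai's theorem
\cite{Sakai}. Constrained Gaussian droplets were studied by Armstrong, Serfaty
and Zeitouni \cite{ASZ}, and computed for straight walls by Byun \cite{Byun} and
by Wang and Zeng \cite{WZ}. Byun found whiskers and the contact law
$\pi|x|/\log(1/|x|)$ in the half-plane example, and
Theorem~\ref{thm:structure}(c) shows that this behavior is general. Related
results on free boundaries include the tangential contact theorem of Shahgholian
and Uraltseva \cite{SU} for a Dirichlet boundary, and the conformal analysis of
branch points in the Bernoulli problem by De Philippis, Spolaor and Velichkov
\cite{DSV}.

\subsection{Outline of the main ideas}
We use a local Schwarz function $\sigma$, obtained by polarizing $Q$ as in
\cite{HS}. When the wall is the real axis, the holomorphic function
$p=(z-\sigma)/2\imag$ is positive on free arcs. On the wall it is nonpositive up
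to a quadratic error. A factorization in the spirit of Carleman's similarity
principle removes this error, and leaves a function which reflects across the
boundary. Its sign changes are the junctions, so these are finite in number.
Expansions at the junctions then show that the geometry degenerates at most
polynomially near $Z$.

The orthogonal foliation flow of \cite{HW-ONP,HW-RH} needs a smooth boundary
layer. Ours changes its width from $n^{-1/2}$ to $n^{-1}$, and folds over itself
along whiskers. We therefore prove an approximate reproducing formula, and
correct its kernel to a polynomial by a $\bar\partial$-estimate, following the
scheme of \cite{BBS}. The formula comes from Stokes' theorem, applied to a
cut-off function with the profile of the weight. This use of the profile is
borrowed from the soft Riemann--Hilbert approach \cite{IT,Hed}. The formula is
linear, so the two sides of a whisker can be treated separately. The singular
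points are suppressed by a rational factor which vanishes there to high order and
is close to one in the mean.

\subsection{Notational conventions}
We write $\partial=\frac12(\partial_x-\imag\partial_y)$ and
$\Delta=4\partial\bar\partial$. The open disk with center $z$ and radius $r$ is
$B(z,r)$. Positive constants $c$, $C$, $M$ may change from line to line, and
$f\asymp g$ means that $cf\le g\le Cf$.

\section{Extensions and applications}

\subsection{The polynomial Bergman kernel}
Let $K_n$ be the reproducing kernel of $\Pol_n$. Theorem~\ref{thm:main} is the
case $\zeta'=\infty$ of the following result, which extends the exterior
asymptotics of \cite{AC} and \cite[Subsection~2.2]{HW-RH}.

\begin{thm}\label{thm:kernel}
Assume {\rm(H1)} and {\rm(H2)}. Uniformly on compact subsets of
$\calO\times\calO$,
\[
\frac{K_n(\psi(\zeta),\psi(\zeta'))}{\Phi_n(\zeta)\overline{\Phi_n(\zeta')}}
=\kk_n(\zeta,\zeta')+\Ordo(n^{-c}).
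\]
\end{thm}

\subsection{The wave function}
The soft and hard parts of the boundary layer have different widths, but they
share the mass of the wave function according to harmonic measure.

\begin{cor}\label{cor:wave}
In the setting of Corollary~\ref{cor:connected}, the probability measures
$1_\scrD|P_n|^2\e^{-2nQ}\omega\,\dA$ converge weakly to the harmonic measure of
$\Omega$ at infinity.
\end{cor}

\subsection{The Gaussian weight on a half-plane}
Every exponent between $\frac12$ and $1$ occurs already for the Ginibre ensemble.

\begin{prop}\label{prop:halfplane}
Let $Q=|z|^2/2$ and $\scrD=\{\re z>x_0\}$, where $-1<x_0<\sqrt2$. Then
Corollary~\ref{cor:connected} applies, and $(1+\theta)/2=\varkappa/2\pi$, where
$\varkappa\in(\pi,2\pi)$ is determined by
\begin{equation}\label{eq:kappa}
x_0=\frac{\varkappa\cos\varkappa-\sin\varkappa}
{\sqrt{\pi(\varkappa-\sin\varkappa\cos\varkappa)}}.
\end{equation}
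\end{prop}

For $x_0=0$ the equation reads $\tan\varkappa=\varkappa$, and hence
\[
\int_{\re z>0}|\pi_n|^2\e^{-n|z|^2}\dA\sim C\,n^{-0.7151\ldots}\,\e^{-2n\ell}.
\]

\section{The boundary of the droplet}\label{s:droplet}

Throughout this section we assume (H1).

\subsection{Preliminaries}
We use three known facts.
\begin{itemize}
\item The function $\check Q$ is continuous, with $u\ge0$ everywhere on
$\overline\scrD$ and $u=0$ everywhere on $\calS$ \cite[Chapter~I]{ST}.
\item In $\scrD$, the function $\check Q$ is locally $C^{1,1}$, and
$2\pi\mu=1_\calS\Delta Q\,\dA$. This is the regularity theorem for the classical
obstacle problem, see \cite{HM}.
\item A solution of the interior thin obstacle problem for the Laplacian, with a
$C^{1,\alpha}$ obstacle on a line, is $C^1$ up to the line from either side
\cite[Theorem~1]{RS}.
\end{itemize}
Near a point of the wall we always use a conformal coordinate $z=x+\imag y$ in
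which $\scrD=\{y>0\}$. The potential $U$ of $\mu|_\scrD$ is $C^{1,\alpha}$, since
this measure has bounded density. The function $\check Q-U$ is continuous and
subharmonic, and its Riesz mass lies on the wall. On the wall it is at most $Q-U$,
with equality on the support of the Riesz mass. So the third fact applies to
$U-\check Q$. We conclude that $u$ is $C^1$ up to the wall from either side, and
that $\check Q$ is Lipschitz on $\C$.

Put $a(x)=u_y(x,0+)$ and $b(x)=u_y(x,0-)$. The line density of $\mu$ on the wall
is $(b-a)/2\pi$, so $a=b$ off $\calS$. Since $u\ge0$ on $\overline\scrD$, we have
\begin{equation}\label{eq:bc}
\nabla u=0\ \text{ on }\calS\cap\scrD,\qquad
u_x=0\ \text{ and }\ 0\le a\le b\ \text{ on }\calS\cap\partial\scrD.
\end{equation}

\begin{lem}\label{lem:cont}
The set $\hat\C\setminus\calS$ has finitely many components. Each component $G$
is the image of a circle domain $\calO$ under a conformal map $\psi$ which
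extends continuously to $\partial\calO$.
\end{lem}

\begin{proof}
Choose $\rho,c_1>0$ such that $\Delta Q>4c_1$ within distance $\rho$ of $\calS$.
We take $\rho$ so small that from any $w\notin\overline\scrD$ with
$\dist(w,\calS)<\rho$ one can move a distance $\rho$ along the outer normal of
the wall, while the distance to $\overline\scrD$ increases at unit speed.

Every bounded component $G$ contains a point at distance at least $\rho$ from
$\calS$. Otherwise, the motion just described shows that
$G\subset\overline\scrD$. Then $u$ would be nonnegative and strictly subharmonic
in $G$ with zero boundary values, which is absurd. Hence there are finitely many
components. Each component of $\calS$ carries mass, so none is a point, and
Koebe's theorem on finitely connected domains supplies $\calO$ and $\psi$.

Fix $\zeta_0\in\partial\calO$, and put $G_r=\psi(\calO\cap B(\zeta_0,r))$ and
$\gamma_r=\psi(\calO\cap\partial B(\zeta_0,r))$. By the length-area method, the
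length of $\gamma_r$ tends to zero along a sequence $r\to0$. Moreover,
$\dist(\cdot,\calS)$ and $u$ tend to zero uniformly on $G_r$. Let
$0<\rho_1<\rho$. It suffices to show that, for small $r$, no point $w\in G_r$ has
distance greater than $\rho_1$ from $\gamma_r$.

If $w\notin\overline\scrD$, the normal segment of length $\rho_1$ from $w$ misses
$\partial G_r\subset\calS\cup\gamma_r$. It therefore stays in $G_r$, although it
ends at distance at least $\rho_1$ from $\calS$. If $w\in\overline\scrD$, the
function $u(z)-c_1|z-w|^2$ is strictly subharmonic in $G_r$, nonpositive on
$\partial G_r$, and nonnegative at $w$. Both cases are impossible.
\end{proof}

\subsection{Reflection across the boundary}\label{ss:reflect}
Fix a component $G$ and a point $\zeta_0\in\partial\calO$. By a M\"obius map, we
identify a neighborhood of $\zeta_0$ in $\calO$ with a small upper half-disk
$B^+$ centered at $t=0$. We normalize $\psi(0)=0$. Let $q(z,w)$ be holomorphic
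near the origin with $q(z,\bar z)=\partial Q(z)$, so that
$\partial_wq(z,\bar z)=\frac14\Delta Q(z)>0$.

The holomorphic function $\calC=(\partial\check Q)\circ\psi$ is continuous up to
the real axis. This is clear unless a real point is mapped to the wall and all
its neighborhoods in $B^+$ have images meeting the wall. In that case the image
point is a limit of wall points outside $\calS$. So $a=b$ there, and
$\nabla\check Q$ is continuous at that point.

If $\calC(0)=q(0,0)$, the implicit function theorem defines a function $\sigma$
by
\[
q(\psi,\sigma)=\calC,\qquad\sigma(0)=0.
\]
It is holomorphic in $B^+$ and continuous up to the axis. By \eqref{eq:bc}, we
have $\sigma=\bar\psi$ at all real $t$ with $\psi(t)\in\scrD$. If $\psi(0)$ is on
the wall, we also put $R=q(\psi,\psi)-\calC$, which equals
$(\partial u)\circ\psi$ wherever $\psi$ is real. There are two reflection rules.
\begin{itemize}
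\item[(F)] If $\sigma=\bar\psi$ on a real interval, then $\psi$ and $\sigma$
continue across it by $\psi(\bar t)=\overline{\sigma(t)}$ and
$\sigma(\bar t)=\overline{\psi(t)}$.
\item[(W)] If $\psi$ maps a real interval into the wall, then $\psi$ is real and
$R=-\frac\imag2u_y$ is imaginary there. They continue by
$\psi(\bar t)=\overline{\psi(t)}$ and $R(\bar t)=-\overline{R(t)}$.
\end{itemize}
In either case $\calC$ continues holomorphically, and $\check Q\circ\psi$
harmonically.

If $\psi(0)\in\scrD$, then (F) applies near $t=0$. If $\psi(0)$ is on the wall
and $R(0)\ne0$, then $\nabla u\neq0$ at all nearby boundary points of $B^+$, so
(W) applies. It remains to consider a point of the wall with $R(0)=0$. Put
\[
p=\frac{\psi-\sigma}{2\imag}.
\]
Then $R=2\imag\,p\,m(\psi,p)$, where $m$ is holomorphic near the origin and
$m(x,0)=\frac14\Delta Q(x)>0$ for real $x$. For real $t$, \eqref{eq:bc} gives
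\begin{equation}\label{eq:p}
\begin{cases}
p=\im\psi>0&\text{if }\psi(t)\in\scrD,\\
p\,m(\psi,p)=-\frac14u_y\le0&\text{if }\psi(t)\in\partial\scrD.
\end{cases}
\end{equation}
In particular $|\im p|\le C|p|^2$ on the axis. Also, (F) applies on any interval
where $\re p\ge0$, and (W) applies on any interval where $\re p\le0$.

\begin{lem}\label{lem:factor}
Suppose that $p\not\equiv0$. Near the origin we have $p=p_0\e^h$. Here $p_0$ is
holomorphic at $0$ and real on the axis, $\e^{\pm h}$ belongs to the Hardy space
$H^4(B^+)$, and $\im h=\arctan(\im p/\re p)$ on the axis. Moreover,
$p_0\re p\ge0$ on the axis.
\end{lem}

\begin{proof}
Put $\vartheta=\arctan(\im p/\re p)$, with $\vartheta=0$ where $p=0$. This is a
continuous function which vanishes at the origin. Extend it from a small interval
to a continuous function of compact support with $\sup|\vartheta|<\pi/8$, and let
\[
h(t)=\frac1\pi\int_\R\frac{\vartheta(x)\,\diff x}{x-t}.
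\]
By Zygmund's theorem on conjugate functions of bounded functions
\cite[Section~III.2]{Garnett}, we have $\e^{\pm h}\in H^4(B^+)$. Thus
$p_0=p\e^{-h}$ is in $H^4(B^+)$ and has real boundary values near $0$, so it
reflects. Finally, $\re p=p_0|\e^h|\cos\vartheta$ almost everywhere, and $\re p$
is continuous.
\end{proof}

If $p\equiv0$, or if $p_0$ vanishes to even order (possibly zero) at the origin,
then one of the two rules applies across $t=0$. Otherwise
\[
p_0(t)=c_0t^k+\Ordo(t^{k+1}),\qquad c_0\in\R\setminus\{0\},\quad k\text{ odd},
\]
and we call $\zeta_0$ a \emph{junction}. Then (F) applies on the side $c_0t>0$,
and (W) on the side $c_0t<0$. At every point which is not a junction, $\psi$ and
$\calC$ are holomorphic. Junctions are isolated, and hence finite in number.

\subsection{Expansion at a junction}
We need an elementary fact about Cauchy integrals. Let $J\ge1$ be an integer, and
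let $f\in H^1(B^+)$. Suppose that $g=\im f$ is $C^1$ on the punctured diameter,
with $g=\Ordo(|t|^{J-1/2})$ and $g'=\Ordo(|t|^{J-3/2})$. Then, near the origin,
\begin{equation}\label{eq:cauchy}
f(t)=\text{a real polynomial}+\Ordo(|t|^{J-1/2}).
\end{equation}
Indeed, $f$ differs from the Cauchy integral of $g$ by a function which is
holomorphic at $0$ and real on the axis. We insert
\[
\frac1{x-t}=\sum_{j<J}\frac{t^j}{x^{j+1}}+\frac{t^J}{x^J(x-t)},
\]
and note that the Cauchy integral of $g(x)x^{-J}$ is $\Ordo(|t|^{-1/2})$.

\begin{lem}\label{lem:junction}
At a junction there are real polynomials $T(t)=c_0t^k+\cdots$ and $A$, with
$A(0)=0$ and $\deg A<k$, such that
\begin{equation}\label{eq:expansion}
p=T(t)+\Ordo(|t|^{2k-1/2}),\qquad
\psi=A(t)+\frac{|c_0|}{\pi}\,t^k\log\frac1t+\Ordo(|t|^k).
\end{equation}
If $k\ge3$, then $A$ vanishes to order one or two at the origin. In all cases
$p'/\psi'\to0$ as $t\to0$.
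\end{lem}

\begin{proof}
The two rules continue $\psi$ and $p$ to the sector $-\pi<\arg t<2\pi$, with
$|p(\bar t)|\asymp|p(t)|$. We apply the sub-mean value inequality to $|p|^4$ on
$B(t,|t|/2)$ and use that $\e^h\in L^4(B^+)$. This gives $p=\Ordo(|t|^{k-1/2})$
in the whole sector.

On the side $c_0t>0$ we have $\vartheta=0$. On the other side, \eqref{eq:p} gives
\[
\vartheta=-\im\log\big(m(\psi,p)/m(\psi,0)\big).
\]
The logarithm is holomorphic and $\Ordo(|p|)$ in the sector. By Cauchy's
estimates, \eqref{eq:cauchy} applies to $h$ with $J=k$. Since $p=p_0\e^h$, this
proves the expansion of $p$.

By \eqref{eq:p}, $\im\psi$ equals $p$ for $c_0t>0$ and vanishes for $c_0t<0$. Let
$L(t)=\imag+\frac1\pi\log\frac1t$ if $c_0>0$, and $L(t)=\frac1\pi\log t$ if
$c_0<0$. On the axis, $\im L$ is the indicator function of $\{c_0t>0\}$. So the
imaginary part of $\psi-TL$ is $p-T$ on that side, and zero on the other. As
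$p-T$ reflects across the side $c_0t>0$, we may apply \eqref{eq:cauchy} with
$J=2k$. This proves the expansion of $\psi$.

The two rules show that this expansion, and the bound $p=\Ordo(|t|^k)$, persist
in the larger sector. They may therefore be differentiated. If $k\ge3$ and
$A=\Ordo(t^3)$, then $\psi(rt)/\psi(r\imag)\to(t/\imag)^j$ as $r\to0$, for some
$j\ge3$. By Hurwitz's theorem this contradicts the injectivity of $\psi$ on
$B^+$. The last assertion now follows by differentiation.
\end{proof}

\subsection{Separation of boundary arcs}
Where $\psi$ is holomorphic, injectivity likewise forces $\psi-\psi(\zeta_0)$ to
vanish to order one or two. So at every boundary point, $\psi(B^+)$ is a
curvilinear \emph{sector} of opening $\pi$ or $2\pi$, bounded by two $C^1$
\emph{half-arcs}. Apart from the vertex, each half-arc is analytic and lies
either in $\scrD$ (it is \emph{free}) or in the wall.

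Sectors which belong to different boundary points are disjoint. Hence a point
$z_0\in\partial\calS$ is the vertex of at most two sectors. By
Lemma~\ref{lem:cont}, their union agrees with $\C\setminus\calS$ near $z_0$.

\begin{lem}\label{lem:sep}
Suppose that two half-arcs leave $z_0$ in the same direction. Then either they
are separated by at least $c|z-z_0|^M$, or both lie in the wall and
$b-a\ge c|z-z_0|^M$ on them.
\end{lem}

\begin{proof}
Suppose first that no sector at $z_0$ comes from a junction. The half-arcs are
graphs over their common tangent, given by convergent Puiseux series. So they
either coincide or are separated as claimed. If they coincide, then $\calS$ is
locally an arc, which must carry mass. This arc therefore lies in the wall, and
$b-a$ is a nonzero convergent Puiseux series on it.

Now suppose that there is a junction. By Lemma~\ref{lem:junction}, all half-arcs
at $z_0$ are tangent to the wall. Every free half-arc satisfies $y\ge c|x|^M$, by
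\eqref{eq:expansion} or by analyticity. This settles the case where one of our
two half-arcs is free and the other is not.

In the remaining case the two half-arcs belong to different sectors, since those
of a junction are of different kinds. So there are an upper and a lower sector,
both of opening $\pi$. If $b(0)>0$, then the lower sector is bounded by the wall.
The junction is then the upper sector, so $a(0)=0$ and $b-a\ge c$.

Assume that $b(0)=0$, so that also $a(0)=0$. Both sectors then have a function
$p$. Let $g_+(x)$ and $g_-(x)$ be the values of $\re p$ at the boundary points
with abscissa $x$ of the upper and the lower sector. On two free half-arcs,
$g_+-g_-$ is their vertical distance. On two half-arcs in the wall, \eqref{eq:p}
gives $|g_+-g_-|\le C(b-a)$. It is thus enough to prove that
\begin{equation}\label{eq:gpm}
|g_+(x)-g_-(x)|\ge c|x|^M.
\end{equation}
There are three possibilities for each of the functions $g=g_\pm$.

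(i) The sector is not a junction. Then $g$ is analytic, vanishes at $0$ and does
not change sign. So it vanishes identically or to even order.

(ii) The sector is a junction with $k=1$. By \eqref{eq:expansion} it is the upper
one, and $|g|\sim\pi|x|/\log(1/|x|)$.

(iii) The sector is a junction with $k\ge3$. Then $A(t)=\alpha t+\cdots$, where
$\alpha>0$ for the upper sector and $\alpha<0$ for the lower one. Inverting
$x=\re\psi(t)$ gives
\[
t=A^{-1}(x)-\frac{|c_0|}{\pi\alpha}\Big(\frac x\alpha\Big)^k\log\frac1{|x|}
+\Ordo(|x|^k).
\]
We insert this in $T$ and put $\gamma=c_0/\alpha^k$. The result is
\[
g_\pm(x)=T_\pm(x)\mp\frac k\pi\,\gamma|\gamma|\,x^{2k-1}\log\frac1{|x|}
+\Ordo(|x|^{2k-1}),
\]
where $T_\pm(x)=\gamma x^k+\cdots$ is a real polynomial.

At least one sector is a junction. So either $g_+$ and $g_-$ have different
leading terms, and \eqref{eq:gpm} is clear, or both are of type (iii) with the
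same $k$ and $\gamma$. In the latter case the logarithmic terms have opposite
signs. Their difference cannot be cancelled by a polynomial, and \eqref{eq:gpm}
holds with $M=2k-1$.
\end{proof}

We call a point $\xi\in\partial\calS$ \emph{$r$-regular} if the following holds
in the disk $B(\xi,r)$.
\begin{itemize}
\item[(R1)] The set $\partial\calS$ is a single analytic arc $\gamma$ which
crosses the disk. Either the disk lies in $\scrD$, or $\gamma$ is the part of the
wall in the disk.
\item[(R2)] Either $\calS$ is one closed side of $\gamma$, or
$\calS=\gamma\subset\partial\scrD$ and the line density of $\mu$ is at least $r$.
\item[(R3)] From each side of $\gamma$ which is not in $\calS$, the map
$\psi^{-1}$ continues univalently to the disk, with $r\le|(\psi^{-1})'|\le1/r$,
and $\check Q$ continues to a harmonic function $V$ with $|V|\le1/r$. On
$\gamma$, the function $|\nabla(Q-V)|$ either vanishes identically or is at least
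$r$.
\end{itemize}

\begin{prop}\label{prop:regular}
There are a finite set $Z\subset\partial\calS$ and a constant $M$ such that every
$\xi\in\partial\calS\setminus Z$ is $r$-regular for $r=\dist(\xi,Z)^M/M$.
\end{prop}

\begin{proof}
Consider a sector at $z_0\in\partial\calS$ and a small real $t_0\ne0$. Either
$\psi$ is holomorphic at $t=0$, or Lemma~\ref{lem:junction} applies. In both cases
$\psi$ is univalent on $B(t_0,|t_0|/10)$, and $\calC$ is bounded there. On this
disk, $|\psi-z_0|$ and $|\psi'|$ are bounded above and below by powers of $|t_0|$.

The distance from a free half-arc to the wall is at least a power of $|t_0|$. So
is $|R|$ on a half-arc in the wall, unless it vanishes identically. This follows
from analyticity at $t=0$ or, at a junction, from $|p|\asymp|t|^k$. Half-arcs
with different directions are separated by $c|z-z_0|$, and
Lemma~\ref{lem:sep} handles those with the same direction.

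Hence every boundary point $\xi\ne z_0$ in a neighborhood of $z_0$ is $r$-regular
for all $r\le|\xi-z_0|^M$. We cover $\partial\calS$ by finitely many such
neighborhoods, and let $Z$ be the set of their centers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Part (b) is contained in Lemma~\ref{lem:cont} and Subsection~\ref{ss:reflect}.
Part (a) follows from (b) and Proposition~\ref{prop:regular}. On the free side of
a junction we have $y=p\sim|c_0t^k|$. By \eqref{eq:expansion}, $|x|$ is asymptotic
to $\frac1\pi|c_0t|\log(1/|t|)$ if $k=1$, and to a multiple of $|t|$ or $t^2$ if
$k\ge3$. This gives the three contact laws. If $k=1$, the sector lies above the
wall. Since $\{y<0\}$ does not meet $\calS$, the half-arc in the wall is then a
whisker.
\end{proof}

\subsection{A lower bound off the droplet}
From now on, $\psi:\calO\to\Omega$ is the map of Subsection~\ref{ss:main}.

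\begin{lem}\label{lem:loj}
Assume also {\rm(H2)}. If $\zeta\in\calO$ is close to $\partial\calO$ and
$\psi(\zeta)\in\overline\scrD$, then
$u(\psi(\zeta))\ge c\dist(\zeta,\partial\calO)^M$.
\end{lem}

\begin{proof}
By compactness we may work near one boundary point. Suppose that it is not a
junction. Then $u\circ\psi$ is the restriction of a real-analytic function. On
the compact semianalytic set $\{t\in\overline{B^+}:\psi(t)\in\overline\scrD\}$ it
vanishes only where $\im t=0$. The claim is then \L{}ojasiewicz's inequality
\cite[Theorem~6.4]{BM}.

At a junction, Koebe's one-quarter theorem gives
$\dist(\psi(t),\calS)\ge c(\im t)^2$. So it suffices to bound $u(z)$ from below
by a power of $\dist(z,\calS)$, for $z$ in the sector with $y\ge0$. We
differentiate $\partial u=q(z,\bar z)-q(z,\sigma)$ and use that
$\diff\sigma/\diff z=1-2\imag p'/\psi'\to1$. This gives
$\partial^2u\to-\frac14\Delta Q(0)$, and hence $u_{yy}\to\Delta Q(0)>0$ at the
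vertex.

Suppose that the vertical line through $z$ meets a half-arc. We join $z$ to a
half-arc by a vertical segment within the sector. At the far endpoint $u=0$, and
by \eqref{eq:bc} the derivative of $u$ towards $z$ is nonnegative. So
$u(z)\ge c\dist(z,\calS)^2$.

Otherwise the opening is $2\pi$, so that $k\ge3$, and $z$ lies ahead of the tip.
On the real axis ahead of the tip, $t$ is asymptotically imaginary and
$|t|\asymp|x|^{1/2}$. There $\partial u=R\sim2\imag\,m(0,0)c_0t^k$ is
asymptotically real, because $k$ is odd. Hence $|u_x|\asymp|x|^{k/2}$ and
$u_y=\Ordo(|x|^{k/2})$ on this part of the axis. As $u\ge0$ there, we obtain
\[
u(x,y)\ge c|x|^{k/2+1}-C|x|^{k/2}y+cy^2\ge c'\big(|x|^{k/2+1}+y^2\big),
\]
where the last step uses $k>k/2+1$.
\end{proof}

\section{An approximate reproducing formula}\label{s:repro}

We now assume (H1) and (H2). We fix a compact set $X\subset\calO$, and all
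estimates are uniform for $\zeta'\in X$.

\subsection{The Szeg\H{o}--Widom kernel}
The following facts are standard, see \cite{Widom}. We orient $\partial\calO$
positively with respect to $\calO$.

\begin{lem}\label{lem:widom}
There is a neighborhood $W$ of $\partial\calO$, independent of $n$ and $\zeta'$,
with the following properties. The function $\kk=\kk_n(\cdot,\zeta')$ continues
to $\calO\cup W$, with $|\kk|\le C$ and $|\kk(\zeta')|\ge c$. There is a
multivalued differential $\phi\,\diff\zeta$ on $\calO\cup W$, with multipliers
inverse to those of $\kk$, whose only singularity is a simple pole at $\zeta'$
with residue one. It satisfies $|\phi|\le C$ on $W$, and
\begin{equation}\label{eq:dual}
\frac{1}{2\pi\imag}\,\phi\,\diff\zeta=\bar\kk\,\diff\varpi
\qquad\text{on }\partial\calO .
\end{equation}
\end{lem}

\begin{proof}
The period matrix of the harmonic measures of all the boundary circles but one is
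invertible. So there is a zero-free $E_n\in\calH_n$ such that $\log|E_n|$ is a
linear combination of these harmonic measures with bounded coefficients. It
follows that $\|\kk\|^2=\kk_n(\zeta',\zeta')\asymp1$.

Let $\zeta_*$ be the center of a boundary circle. By Cauchy's formula, the measure
\[
E_n\bar\kk\,\diff\varpi-\frac{E_n(\zeta')}{2\pi\imag}
\Big(\frac1{\zeta-\zeta'}-\frac1{\zeta-\zeta_*}\Big)\diff\zeta
\]
annihilates the single-valued Hardy space. By the F. and M. Riesz theorem, it is
the boundary value of a holomorphic differential of class $H^2$. This defines
$\phi$. As $\varpi'$ is positive and analytic, \eqref{eq:dual} continues each of
$\kk$ and $\phi$ across the circles by reflection of the other. The uniform
$H^2$ bounds then give uniform bounds on a fixed neighborhood.
\end{proof}

\subsection{The boundary layer}\label{ss:layer}
Let $\eps>0$ be small, and put
\[
\delta=n^{-\eps},\qquad\eta=n^{-2/5}.
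\]
Constants $C$ which appear in exponents do not depend on $\eps$. We fix $\eps$ so
small that the finitely many quantities $C\eps$ below are as small as required.

Let $s(\zeta)$ be the signed distance to $\partial\calO$, positive in $\calO$.
Let $\hat\zeta$ be the nearest boundary point, and $d(\zeta)=\dist(\zeta,\calE)$.
We work on the open set $\calU\subset\hat\C$ and in the layer $\calL$ given by
\[
\calU=\{d>\delta^2,\ s>-2\eta\},\qquad\calL=\{\zeta\in\calU:\ s<2\eta\}.
\]
We take $\chi=\chi_1\chi_2$, where $0\le\chi_1,\chi_2\le1$ are smooth with
gradients $\Ordo(n)$. The function $\chi_1$ vanishes for $d\le2\delta^2$ and
equals one for $d\ge3\delta^2$. The function $\chi_2$ vanishes for
$s\le-3\eta/2$ and equals one for $s\ge-\eta$.

For $\zeta\in\calL$, the point $\psi(\hat\zeta)$ is $n^{-C\eps}$-regular by
Proposition~\ref{prop:regular}. Hence $\psi$ continues to $\calU$, and so does the
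harmonic function $V=\check Q\circ\psi$. A point near a regular boundary point
can have preimages in $\calU$ only under the one or two branches in (R3). So the
continued map $\psi$ is locally univalent and at most two-to-one on $\calU$.

The boundary values of $H_n$ are $\Ordo(\log n+|\log d|)$. They extend
holomorphically to the disks $B(\hat\zeta,n^{-C\eps})$, with bound $C\log n$. By
reflection, $H_n$ and $\Phi_n$ continue to $\calU$ as well, and
\begin{equation}\label{eq:bounds}
|H_n|+\big|\log|\psi'|\big|\le C\log n\ \text{ on }\calU,\qquad
|\nabla H_n|+\big|\nabla\log|\psi'|\big|\le n^{C\eps}\ \text{ on }\calL .
\end{equation}

Put $\tilde u=Q\circ\psi-V$. On each component of $\partial\calO\setminus\calE$
we define an exponent $j$, a function $\lambda$ and an interval $J$:
\[
\begin{array}{llll}
\text{soft:}& j=2,&\lambda=\sqrt{n\Delta Q}\,|\psi'|,& J=\R;\\
\text{critical:}& j=2,&\lambda=\sqrt{n\Delta Q}\,|\psi'|,& J=\R_\pm;\\
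\text{hard:}& j=1,&\lambda=2n\beta|\psi'|,& J=\R_\pm .
\end{array}
\]
The sign is chosen so that, locally, $\psi(\zeta)\in\scrD$ if and only if
$s\in J$. We extend $\lambda$ by $\lambda(\zeta)=\lambda(\hat\zeta)$. On $\calL$
we have $\lambda\ge n^{1/j-C\eps}$ and $|\nabla\log\lambda|\le n^{C\eps}$.

On soft and critical arcs, $\tilde u$ and its gradient vanish, so
$\partial_s^2\tilde u=\Delta Q\,|\psi'|^2$. On hard arcs, $\tilde u$ vanishes and
increases towards $\scrD$ with slope $\beta|\psi'|$, by \eqref{eq:bc}. Taylor's
formula gives
\begin{equation}\label{eq:taylor}
2n\tilde u=|\lambda s|^j\big(1+\Ordo(n^{C\eps}|s|)\big),
\qquad s\in J,\quad|s|\le n^{-C\eps},
\end{equation}
provided that $d(\hat\zeta)\ge\delta^2/2$. Moreover,
\begin{equation}\label{eq:detach}
\check Q\circ\psi-V\ge n^{-C\eps}s^2\qquad\text{on }\calU\setminus\calO .
\end{equation}
Indeed, if the far side of the arc lies in $\calS$, the left-hand side is
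$\tilde u$. Otherwise the arc is a whisker. The left-hand side then vanishes on
it, and has normal derivative at least $n^{-C\eps}$ by (R2).

Next we define a cut-off function with the profile of the weight. Let
$\varrho(x)=\e^{-|x|^j}$ for $x\in J$ with $|x|^j\le\log n$, and $\varrho(x)=0$
otherwise. Put
\[
\Theta(\zeta)=\int_{-\infty}^{\lambda s}\varrho\,\diff x\Big/\int_\R\varrho\,\diff x
\quad\text{on }\calL,\qquad\Theta=1\quad\text{on }\calU\setminus\calL .
\]
This is a Lipschitz function. Its gradient is carried by the set
\[
\calL_0=\{\zeta\in\calL:\ s\in J,\ |\lambda s|^j\le\log n\},
\]
on which $|s|\le n^{-1/2+C\eps}$. Finally, we introduce the measure
\[
\diff\nu_n=1_{\psi^{-1}(\scrD)}\,\e^{2H_n-2n\tilde u}\,(\omega\circ\psi)\,
|\psi'|^2\,\dA\qquad\text{on }\calU .
\]

\begin{lem}\label{lem:layer}
On $\calL_0$ we have
\begin{equation}\label{eq:density}
\diff\nu_n=\big(1+\Ordo(n^{-1/3})\big)\,\varpi'(\hat\zeta)\,\partial_s\Theta\,\dA .
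\end{equation}
Furthermore, $\nu_n(\calU)=\Ordo(1)$, $\nu_n(\calU\setminus\calL_0)=\Ordo(n^{-1/2})$,
and
\begin{equation}\label{eq:small}
\int_\calU\frac{\delta^2}{(\delta+d)^2}\,\diff\nu_n=\Ordo(\delta).
\end{equation}
\end{lem}

\begin{proof}
The weight \eqref{eq:wn} was chosen so that, on all three kinds of arcs,
\[
\e^{2H_n}(\omega\circ\psi)|\psi'|^2=\varpi'\lambda\Big/\int_J\e^{-|x|^j}\diff x .
\]
Together with \eqref{eq:bounds} and \eqref{eq:taylor}, this gives
\eqref{eq:density}. It also gives
$\diff\nu_n\le C\lambda\e^{-|\lambda s|^j/2}\dA$ on all of $\calL$. Integrating
first in $s$, we obtain the remaining claims for the restriction of $\nu_n$ to
$\calL$.

It remains to show that $\calU\setminus\calL$ has negligible mass. Consider a
point of this set with $\psi(\zeta)\in\scrD$. By Lemma~\ref{lem:loj}, (H2) and the
growth of $Q$, there is a constant $\gamma>0$, independent of $\eps$, such that
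$\tilde u\ge cn^{-1/2}$ if $s\ge n^{-\gamma}$. If $2\eta\le s\le n^{-\gamma}$,
then \eqref{eq:taylor} applies and gives $n\tilde u\ge n^{1/5-C\eps}$. Also,
$\e^{-2n_0u}\omega$ is integrable over $\scrD$ for some fixed $n_0$. Hence
$\nu_n(\calU\setminus\calL)=\Ordo(\exp(-n^{1/10}))$.
\end{proof}

Let $g$ be a function on $\calU$ such that $\Phi_ng$ is single-valued, and define
\[
[g](z)=\sum_{\zeta\in\calU,\ \psi(\zeta)=z}\Phi_n(\zeta)g(\zeta).
\]
For $P\in\Pol_n$ we put $f_P=(P\circ\psi)/\Phi_n$, which is holomorphic on
$\calU$, the point at infinity included. Since $\psi$ is at most two-to-one, a
change of variables gives
\begin{equation}\label{eq:transfer}
\langle P,[g]\rangle=\int f_P\,\bar g\,\diff\nu_n,\qquad
\|[g]\|^2\le2\int|g|^2\diff\nu_n,\qquad
\int|f_P|^2\diff\nu_n\le2\|P\|^2 .
\end{equation}

\subsection{Damping the singular points}
Near $\calE$ we have only the following crude estimate of Bernstein--Walsh type.

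\begin{lem}\label{lem:BW}
Every $P\in\Pol_n$ satisfies $|P|\le Cn\|P\|\,\e^{n\check Q}$ on $\C$.
\end{lem}

\begin{proof}
By the maximum principle, $|P|\e^{-n\check Q}$ attains its supremum $\Lambda$ at a
point $z_0\in\calS$. As $\check Q$ is Lipschitz, $|P|\le C|P(z_0)|$ on
$B(z_0,1/n)$. By Cauchy's estimates, $|P|\ge\frac12|P(z_0)|$ on $B(z_0,c/n)$. A
fixed proportion of this disk lies in $\scrD$, and $Q\le\check Q(z_0)+C/n$ there.
Hence $\|P\|\ge c\Lambda/n$.
\end{proof}

For $e\in\calE$, let $e^*\notin\calO$ be the point at distance $\delta$ from $e$
along the normal. For a large fixed integer $N$, put
\[
\Upsilon(\zeta)=\prod_{e\in\calE}\Big(\frac{\zeta-e}{\zeta-e^*}\Big)^N .
\]
On $\calU$ we have $|\zeta-e^*|\ge c(\delta+|\zeta-e|)$. Therefore, with constants
depending on $N$,
\begin{equation}\label{eq:damp}
|\Upsilon-1|\le\frac{C\delta}{\delta+d}\ \text{ on }\calU,\qquad
|\Upsilon|\le Cn^{-\eps N}\ \text{ where }d\le3\delta^2 .
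\end{equation}
We choose $N$ after $\eps$, so large that $n^{-\eps N}$ absorbs the fixed powers
$n^C$ which occur below.

\begin{prop}[Approximate reproducing formula]\label{prop:repro}
Let $\kk=\kk_n(\cdot,\zeta')$. For all $P\in\Pol_n$,
\[
f_P(\zeta')=\langle P,[\chi\kk]\rangle+\Ordo\big(\delta^{1/2}\|P\|\big).
\]
In particular, $|f_P|\le C\|P\|$ on $X$.
\end{prop}

\begin{proof}
The function $\chi_1\Theta$ is Lipschitz, has compact support in $\calU$, and
equals one near $\zeta'$. The differential $\Upsilon f_P\phi\,\diff\zeta$ is
single-valued on $\calU$, and its only singularity is a simple pole at $\zeta'$.
By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\Upsilon(\zeta')f_P(\zeta')=-\frac1\pi\int_\calU\Upsilon f_P\,\phi\,
\big(\chi_1\bar\partial\Theta+\Theta\,\bar\partial\chi_1\big)\dA .
\end{equation}

We begin with the second term. On $\calO$ we have $V=\check Q\circ\psi$. A point
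of $\calU\setminus\calO$ with $\Theta\ne0$ lies in $\calL_0$, and there
$n(\check Q\circ\psi-V)\le n\tilde u\le\log n$. By Lemma~\ref{lem:BW} and
\eqref{eq:bounds}, we thus have $|f_P|\le n^C\|P\|$ wherever $\Theta\neq0$. By
\eqref{eq:damp}, the second term contributes $\Ordo(n^{-1}\|P\|)$.

For the first term, let $\mathbf n$ be the unit normal at $\hat\zeta$ which points
into $\calO$, viewed as a complex number. Then $\bar\partial s=\mathbf n/2$, and
on $\calL_0$,
\[
\bar\partial\Theta=\big(\bar\partial s+s\,\bar\partial\log\lambda\big)\partial_s\Theta
=\big(\tfrac12\mathbf n+\Ordo(n^{-1/3})\big)\partial_s\Theta .
\]
On $\partial\calO$ we have $\diff\zeta=-\imag\mathbf n|\diff\zeta|$, so
\eqref{eq:dual} reads $-\phi\,\mathbf n/2\pi=\bar\kk\varpi'$. By
Lemma~\ref{lem:widom} and \eqref{eq:density}, it follows that
\[
-\frac1\pi\,\phi\,\bar\partial\Theta\,\dA
=\big(\bar\kk+\Ordo(n^{-1/3})\big)1_{\calL_0}\,\diff\nu_n .
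\]
By Lemma~\ref{lem:layer} and \eqref{eq:damp}, the function
$\Upsilon\chi_11_{\calL_0}-\chi$ has norm $\Ordo(\delta^{1/2})$ in $L^2(\nu_n)$.
The Cauchy--Schwarz inequality and \eqref{eq:transfer} now turn
\eqref{eq:stokes} into
\[
\Upsilon(\zeta')f_P(\zeta')=\langle P,[\chi\kk]\rangle
+\Ordo\big(\delta^{1/2}\|P\|\big).
\]
Since $\|[\chi\kk]\|=\Ordo(1)$ and $\Upsilon(\zeta')=1+\Ordo(\delta)$, both
assertions follow.
\end{proof}

\section{Proofs of the asymptotic formulas}

\subsection{Correction to a polynomial}
We use H\"ormander's estimate \cite[Theorem~4.4.2]{Hormander} in the following
form. If $\varphi$ is subharmonic on $\C$, then the equation $\bar\partial v=g$
has a solution with
\[
\int_\C\frac{|v|^2\e^{-\varphi}}{(1+|z|^2)^2}\,\dA\le\int_\C|g|^2\e^{-\varphi}\,\dA .
\]

\begin{lem}\label{lem:poly}
Let $\kk=\kk_n(\cdot,\zeta')$. There is a polynomial $T\in\Pol_n$ with
$\|T-[\chi\kk]\|=\Ordo(\delta^{1/2})$ and $f_T=\kk+\Ordo(\delta)$ on $X$.
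\end{lem}

\begin{proof}
Put $F=[\chi\Upsilon\kk]$. This function is smooth on $\C$, and it is holomorphic
and $\Ordo(|z|^n)$ outside a fixed compact set. By \eqref{eq:small},
\eqref{eq:transfer} and \eqref{eq:damp}, we have
$\|F-[\chi\kk]\|=\Ordo(\delta^{1/2})$.

Each term of $\bar\partial F$ has the form
$\bar\partial\chi\cdot\Upsilon\Phi_n\kk/\overline{\psi'}$. By \eqref{eq:bounds},
its modulus is at most
\[
n^C\,|\Upsilon|\,\e^{-n(\check Q\circ\psi-V)}\,\e^{n\check Q\circ\psi}.
\]
Where $\bar\partial\chi_1\ne0$, we use \eqref{eq:damp} together with
$V\le\check Q\circ\psi$. Where $\bar\partial\chi_2\ne0$, we use
\eqref{eq:detach}, which gives $n(\check Q\circ\psi-V)\ge n^{1/5-C\eps}$. In
both cases we find that $|\bar\partial F|\le Cn^{-1}\e^{n\check Q}$.

H\"ormander's estimate with $\varphi=2n\check Q$ yields $v$ with
$\bar\partial v=\bar\partial F$ and
\begin{equation}\label{eq:v}
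\int_\C\frac{|v|^2\e^{-2n\check Q}}{(1+|z|^2)^2}\,\dA=\Ordo(n^{-2}).
\end{equation}
Near infinity $v$ is holomorphic, and \eqref{eq:v} forces $v=\Ordo(|z|^n)$. Hence
$T=F-v$ belongs to $\Pol_n$. The function $\e^{-2nu}\omega\,(1+|z|^2)^2$ is
bounded on $\scrD$, uniformly for large $n$, so $\|v\|=\Ordo(n^{-1})$.

On a fixed neighborhood of $X$ we have $F\circ\psi=\Upsilon\Phi_n\kk$ for large
$n$. There $(v\circ\psi)/\Phi_n$ is holomorphic, and $H_n\ge H_1\ge-C$. By
\eqref{eq:v}, the sub-mean value inequality and the maximum principle near
infinity, this quotient is $\Ordo(n^{-1})$ on $X$. As $\Upsilon=1+\Ordo(\delta)$
on $X$, the proof is complete.
\end{proof}

\subsection{The main theorems}
\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:L2} and \ref{thm:kernel}]
Let $Y_{\zeta'}\in\Pol_n$ represent the functional $P\mapsto f_P(\zeta')$. For
finite $\zeta'$,
\[
Y_{\zeta'}=K_n(\cdot,\psi(\zeta'))\big/\overline{\Phi_n(\zeta')}.
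\]
By Proposition~\ref{prop:repro} and Lemma~\ref{lem:poly},
\[
|\langle P,Y_{\zeta'}-T\rangle|\le C\delta^{1/2}\|P\|,\qquad P\in\Pol_n .
\]
Taking $P=Y_{\zeta'}-T$, we obtain $\|Y_{\zeta'}-T\|=\Ordo(\delta^{1/2})$. The
last assertion of Proposition~\ref{prop:repro} applies to this polynomial.
Combined with Lemma~\ref{lem:poly}, it gives
\begin{equation}\label{eq:final}
f_{Y_{\zeta'}}=\kk_n(\cdot,\zeta')+\Ordo(\delta^{1/2})\ \text{ on }X,\qquad
\big\|Y_{\zeta'}-[\chi\kk_n(\cdot,\zeta')]\big\|=\Ordo(\delta^{1/2}).
\end{equation}
The first relation is Theorem~\ref{thm:kernel}, with $c=\eps/2$.

Now take $\zeta'=\infty$. The coefficient of $z^n$ in $P$ is
$\kappa_n\langle P,P_n\rangle$, and $\Phi_n/\psi^n\to\e^{n\ell+H_n(\infty)}$ at
infinity. Hence
\[
Y_\infty=\kappa_n\,\e^{-n\ell-H_n(\infty)}P_n .
\]
Evaluating the first relation in \eqref{eq:final} at infinity, we find that
\[
\kappa_n^2\,\e^{-2n\ell-2H_n(\infty)}=\kk_n(\infty,\infty)+\Ordo(n^{-c}).
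\]
Since $\kk_n(\infty,\infty)\asymp1$, this is the formula for $\kappa_n$. We divide
both relations in \eqref{eq:final} by $\kappa_n\e^{-n\ell-H_n(\infty)}$, and obtain
Theorems~\ref{thm:main} and~\ref{thm:L2}.
\end{proof}

\subsection{The applications}
\begin{proof}[Proof of Corollary~\ref{cor:connected}]
We may take $\calO=\{|\zeta|>1\}$. Then $\varpi'=1/2\pi$ and
$\kk_n(\cdot,\infty)\equiv1$. By \eqref{eq:wn},
\[
H_n(\zeta)=H_1(\zeta)+\tfrac14\big(1+\theta(\zeta)\big)\log n .
\]
We insert this in Theorem~\ref{thm:main}, and use $\|\pi_n\|=1/\kappa_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wave}]
Let $\mathrm m_n$ denote the probability measure in question. Let $g$ be a
bounded, real-valued, real-analytic function on $\C$, and let $|t|\le1$. The
monic orthogonal polynomial minimizes the norm among monic polynomials. So
Corollary~\ref{cor:connected}, applied to the weights $\omega$ and
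$\omega\e^{tg}$, gives
\[
\liminf_{n\to\infty}\int\e^{tg}\,\diff\mathrm m_n
\ge\exp\Big(t\int g\circ\psi\,\diff\varpi\Big).
\]
The integral on the left equals $1+t\int g\,\diff\mathrm m_n+\Ordo(t^2)$,
uniformly in $n$. Letting $t\to0$ from both sides, we find that
$\int g\,\diff\mathrm m_n\to\int g\circ\psi\,\diff\varpi$. Such functions $g$
uniformly approximate every continuous function of compact support, and the limit
is a probability measure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:halfplane}]
By \cite[Theorem~2.2]{Byun}, the droplet is the union of a segment of the wall and
a closed Jordan region attached to it. It is connected and symmetric in the real
axis, and its complement is connected. Thus (H1) holds. On $\Omega$, put
$p=\frac12z+\partial\check Q-x_0$. Then $\partial u=x-x_0-p$, that is,
\[
u_x=2(x-x_0-\re p),\qquad u_y=2\im p .
\]
By \eqref{eq:bc}, the boundary values of $p$ are real. They equal $x-x_0>0$ on the
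free boundary and $-\beta/2\le0$ on the wall. Since $p\sim z/2$ at infinity, it
follows that
\[
p\circ\psi=\tfrac r2(\zeta+\zeta^{-1})-r\cos\alpha,
\qquad r=\psi'(\infty),\quad0<\alpha<\pi .
\]
So the hard arcs are given by $|\arg\zeta|>\alpha$, and $\theta=1-\alpha/\pi$.

On the unit circle we have $\re\psi=x_0+\max\{p\circ\psi,0\}$. Taking Fourier
coefficients, we obtain
\[
\psi=r\zeta+x_0+\frac r\pi(\sin\alpha-\alpha\cos\alpha)
+\frac r\pi(\alpha-\sin\alpha\cos\alpha-\pi)\zeta^{-1}+\Ordo(\zeta^{-2}).
\]
We compare with $p=\frac12z-x_0+\frac1{2z}+\Ordo(z^{-2})$, and put
$\varkappa=2\pi-\alpha$. This gives
\[
x_0=\frac r\pi(\varkappa\cos\varkappa-\sin\varkappa),\qquad
r^2=\frac{\pi}{\varkappa-\sin\varkappa\cos\varkappa},
\]
and hence \eqref{eq:kappa}. These are the relations \cite[(2.3)]{Byun}, which
determine $\varkappa$ uniquely.

It remains to check (H2). At a zero of $u$ in $\Omega\cap\overline\scrD$ we have
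$u_y=0$. Then $p$ is real, so $\zeta$ is real, and $\zeta>1$ because the ray
$\zeta<-1$ is mapped outside $\overline\scrD$. But $\frac12u_x\circ\psi$ is the sum
of $\frac r2\re(\zeta-\zeta^{-1})$ and the Poisson extension of
$\max\{-p\circ\psi,0\}$. So $u_x>0$ on the image of the ray $\zeta>1$, and
therefore $u>0$ there.
\end{proof}

\end{document}
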